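\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\allowdisplaybreaks

\begin{document}
\title{Exponential mixing of stochastic reaction-diffusion equations on the line with multi-well potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the equation
\[
du=\tfrac12\partial_{xx}u\,dt+b(u)\,dt+\sigma(u)\,W(dt,dx),\qquad x\in\R,
\]
with non-degenerate multiplicative space-time white noise and a drift $b=-V'$ whose potential $V$ has several wells. We prove uniqueness of the invariant measure, exponential contractivity, and exponential mixing uniformly in the initial value in three situations. In the first, the noise is small and $V$ has a unique, non-degenerate global minimum. In the second, the noise is small, $b(u)=u-u^3$, and $\sigma$ satisfies an explicit generic condition, which holds for every strictly monotone $\sigma$. In the third, $V$ and the strength of the noise are arbitrary and $\sigma$ is close to a constant. No restriction is placed on the size of the non-convexity. The proofs rest on a finite-time criterion which replaces the strong Feller property. We also show that non-degeneracy and the comparison principle alone do not suffice. There is a smooth, uniformly confining drift $b(t,x,u)$ for which the equation with additive noise remembers its initial value forever.

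\medskip
\noindent\textbf{Keywords:} Stochastic Allen--Cahn equation; multiplicative space-time white noise; invariant measures; exponential mixing; nucleation; unbounded domains.

\noindent\textbf{AMS Subject Classification:} Primary 60H15; Secondary 37A25, 60K35.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the long-time behaviour of the stochastic reaction-diffusion equation
\begin{equation}\label{eq}
\begin{cases}
du(t,x)=\frac12\partial_{xx}u(t,x)\,dt+b(u(t,x))\,dt+\sigma(u(t,x))\,W(dt,dx),& t\ge0,\ x\in\R,\\
u(0,x)=f(x),
\end{cases}
\end{equation}
where $W$ is a space-time white noise on $(\Omega,\mathcal F,\{\mathcal F_t\},\PP)$. We write $u^f$ for the solution and $V(r)=-\int_0^rb$ for the potential. The model case is the Allen--Cahn drift $b(u)=u-u^3$, with $\sigma$ bounded away from zero.

On a bounded interval, a non-degenerate noise makes the solution strong Feller and irreducible, so the invariant measure is unique whatever the shape of $V$; see \cite{Ce}. On the whole space, invariant measures exist for confining drifts \cite{AM,AT}, but much less is known about uniqueness. Shang, Zhai and Zhang \cite{SZZ} showed that the strong Feller property fails on $\R$. They then used the comparison principle to prove exponential contractivity and mixing when
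\begin{equation}\label{diss}
(b(r)-b(s))(r-s)\le-\alpha(r-s)^2,\qquad \alpha>0.
\end{equation}
Condition \eqref{diss} says that $V$ is uniformly convex, so it excludes $u-u^3$. The recent paper \cite{AT} covers this drift, and establishes existence only.

When $V$ has several wells, uniqueness has to come from the noise, and it amounts to the absence of a phase transition. For constant $\sigma$ the dynamics is reversible and equilibrium methods are available. We refer to \cite{BDW} for the $\varphi^4_2$ dynamics and for comments on dimension one, and to \cite{DHYZ} for $\Phi^4_3$ at high temperature. For non-constant $\sigma$ there is no formula for an invariant measure. Moreover, irreversible one-dimensional systems with non-degenerate noise can fail to be ergodic \cite{Ga}. Gray's theorem \cite{Gr} rules this out for attractive nearest-neighbour systems, but only for two-valued spins.

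We assume that $b$ is superlinearly confining and that $\sigma$ is Lipschitz and lies between two positive constants. Our results are as follows.
\begin{itemize}
\item[I.] A finite-time criterion (Theorem \ref{crit}). Suppose that at one large time $T$, the initial value can change $\EE u(T,0)$ by at most a small multiple of $1/T$. Then solutions contract exponentially, and there is a unique invariant measure, which is exponentially mixing. This property is open in $(b,\sigma)$.
\item[II.] Small multiplicative noise (Theorem \ref{small}). This is the main result, and it concerns the metastable regime. We prove exponential mixing for every $\sigma$ when $V$ has a unique, non-degenerate global minimum, with any number of other wells. We also prove it for the Allen--Cahn drift, whose wells have equal depth, whenever an explicit linear functional of $\sigma^2$ is nonzero. In that case the noise selects the well.
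\item[III.] Nearly additive noise (Theorem \ref{add}). For every potential and every strength of the noise, exponential contractivity and mixing hold if $\sigma$ is close enough to a constant. The new points here are contractivity and the irreversible perturbations.
\item[IV.] Non-ergodicity (Theorem \ref{memory}). If the drift may depend on $(t,x)$, the initial value can be remembered forever. This happens with additive noise and with all our hypotheses holding uniformly in $(t,x)$.
\end{itemize}
Two cases remain open for homogeneous coefficients: general $\sigma$ at intermediate strength, and wells of equal depth not covered by II or III, such as the Allen--Cahn drift with a general even $\sigma$. By IV, a proof covering all cases must use the homogeneity of the coefficients. Note also that \cite{SZZ} allows degenerate and unbounded $\sigma$, which we do not.

Several ideas come from interacting particle systems. The criterion is a continuum analogue of a theorem of Holley \cite{Ho}. Its proof combines the comparison argument of \cite{SZZ} with a control argument in the spirit of \cite{HM,BS}. The nucleation mechanism in II has a counterpart for Glauber--Kawasaki dynamics \cite{DN,BPSV}. Noise-induced motion of fronts was studied in \cite{Fu,BB,AMac}. Part III adapts a recursion of Martinelli and Olivieri \cite{MO}. Part IV adapts the hierarchical memory of Tsirelson \cite{Ts}, with sorting in place of the exchange of bits.

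Section 2 contains the hypotheses and the basic estimates. Sections 3, 4, 5 and 6 prove I, II, III and IV, respectively.

\medskip
\noindent\textbf{Convention on constants.} The letters $C,c$ stand for positive constants which may differ between occurrences. They never depend on the initial value or on the small parameter $\eps$.

\section{Framework}

Let $p_t$ be the heat kernel of $\frac12\partial_{xx}$ and $P_t$ its semigroup. Put $L^p_\lambda=L^p(\R,e^{-\lambda|x|}dx)$, and write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. The state space is
\[
E=\{f\in C(\R): f(x)/(1+|x|)\to0\text{ as }|x|\to\infty\},
\]
with the corresponding weighted supremum norm. The following hypotheses are in force throughout.

\medskip
\noindent\textbf{(H1)} $|b(0)|\le L_b$ and $|b(r)-b(s)|\le L_b|r-s|(1+|r|^{\nu-1}+|s|^{\nu-1})$ for some $\nu\geq1$.

\medskip
\noindent\textbf{(H2)} There are $L,c_0>0$ and $q>1$ such that
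\[
b(r)-b(s)\le L(r-s)-c_0(r-s)^q,\qquad r\ge s.
\]

\noindent\textbf{(H3)} $\sigma$ is Lipschitz with constant $L_\sigma$, and $0<\sigma_*\le\sigma\le\sigma^*<\infty$.

\medskip
Every polynomial of odd degree at least three with negative leading coefficient satisfies (H1) and (H2). For $f\in E$, equation \eqref{eq} has a unique continuous $E$-valued mild solution, and it is a Markov process. See \cite{Sa}, and \cite{AT} for the extension to unbounded initial values. All solutions are driven by the same noise. We write $S_t$ for the flow of the equation without noise.

\begin{definition}
Equation \eqref{eq} is \emph{exponentially contracting} if there are $C,\gamma,\lambda_0>0$ such that for all $f,g\in E$,
\begin{align}
\EE\|u^f(t)-u^g(t)\|_{L^1_\lambda}&\le Ce^{-\gamma t}\|f-g\|_{L^1_\lambda},&& t\ge0,\ 0<\lambda\le\lambda_0,\label{ec1}\\
\sup_x\EE|u^f(t,x)-u^g(t,x)|&\le Ce^{-\gamma t},&& t\ge1.\label{ec2}
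\end{align}
These three constants may depend on the strength of the noise.
\end{definition}

The next three lemmas do not use $\sigma_*$. They remain valid if the noise is restricted to an interval $I$, that is, if $\sigma(u)$ is replaced by $\mathbf 1_I(x)\sigma(u)$. Set
\[
z(t,x)=\int_0^t\!\!\int_\R e^{-(t-s)}p_{t-s}(x-y)\sigma(u(s,y))W(ds,dy),\qquad v=u-z.
\]
Then $\partial_tv=\frac12\partial_{xx}v+b(v+z)+z$. By the Burkholder--Davis--Gundy inequality and Kolmogorov's criterion, for every unit square $Q$,
\begin{equation}\label{tail}
\PP\Big(\sup_Q|z|>a\sigma^*\Big)\le Ce^{-ca^2},\qquad a>0.
\end{equation}
The first lemma is a local bound of a known type; compare \cite{MW}.

\begin{lemma}\label{local}
Let $Q=[(t-1)^+,t]\times[x-1,x+1]$. Then
\[
|u(t,x)|\le C\Big(1+\sup_Q|z|+\mathbf 1_{\{t<1\}}\sup_{|y-x|\le1}|f(y)|\Big).
\]
Only the equation on $Q$ is used. In particular, $u^f(t,x)$ has Gaussian tails uniformly in $f\in E$, $t\ge1$ and $x\in\R$.
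\end{lemma}

\begin{proof}
Let $A=C_1(1+\sup_Q|z|)$ with $C_1$ large. By (H2), $b(v+z)+z\le-cv^q$ wherever $v\ge A$. For $t\geq1$ and $C_2$ large, the function
\[
\bar v(s,y)=A+C_2(s-t+1)^{-1/(q-1)}+C_2\big(1-(y-x)^2\big)^{-2/(q-1)}
\]
satisfies $\partial_s\bar v>\frac12\partial_{yy}\bar v-c\bar v^q$ and is infinite on the parabolic boundary of $Q$. Hence $v\le\bar v$. For $t<1$, replace the second term by $\sup_{|y-x|\le1}|f(y)|$. The lower bound is symmetric.
\end{proof}

The second lemma is a weighted form of the estimate in \cite{Sa}.

\begin{lemma}\label{stab}
Let $u_1=u^{f_1}$. Let $u_2$ start from $f_2$ and solve \eqref{eq} with an additional term $F\,dt+H\,W(dt,dx)$, where $F,H$ are predictable and $H$ is bounded. Then for $\tau\ge1$,
\[
\EE\sup_{t\le\tau,\,|x|\le1}|u_1-u_2|\le Ce^{C\tau}\sup_{t\le\tau,\,x\in\R}e^{-|x|/2}\big(|f_1-f_2|(x)+\|F(t,x)\|_{12}+\|H(t,x)\|_{12}\big).
\]
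Here $C$ depends only on $L$ and $L_\sigma$, and $c_0=0$ is allowed in (H2).
\end{lemma}

\begin{proof}
Write $u_1-u_2=w+y$, where $\partial_tw=\frac12\partial_{xx}w+b(u_1)-b(u_2)$ and $w(0)=0$. Where $w\ge|y|$ we have $b(u_1)-b(u_2)\le2Lw$. Comparing $\pm w$ with multiples of $e^{(2L+1)s}\cosh(x'-x)$ gives
\begin{equation}\label{path}
|u_1-u_2|(t,x)\le2\sup_{s\le t,\,x'\in\R}\frac{e^{(2L+1)(t-s)}|y(s,x')|}{\cosh(x'-x)}.
\end{equation}
For $\alpha\ge2L+2$, let $[Y]=\sup_Q\|\sup_Qe^{-\alpha t-|x|/2}|Y|\|_{12}$, where $Q$ ranges over the unit squares in $[0,\tau]\times\R$. Summing over squares in \eqref{path} yields $[u_1-u_2]\le C[y]$.

The field $y$ consists of $P_t(f_1-f_2)$, the convolution of $-F$, and the stochastic convolution of $\sigma(u_1)-\sigma(u_2)-H$. Let $D$ be the supremum on the right side of the assertion. The Burkholder--Davis--Gundy inequality and Kolmogorov's criterion, for the kernel $e^{-\alpha t}p_t$, give
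\[
[y]\le CD+c(\alpha)L_\sigma[u_1-u_2],\qquad c(\alpha)\to0\text{ as }\alpha\to\infty.
\]
If $D<\infty$, then $[y]<\infty$ because $\sigma$ is bounded. It remains to fix $\alpha$ large.
\end{proof}

Suppose that $(b_n,\sigma_n)\to(b,\sigma)$ locally uniformly, with common constants $L_b,\nu,L,L_\sigma,\sigma^*$. Apply Lemma \ref{stab} to the $n$-th equation, with $u_2=u$, $F=(b-b_n)(u)$ and $H=(\sigma-\sigma_n)(u)$. It shows that the solutions converge in $L^1(\Omega)$, locally uniformly in $(t,x)$. This applies in particular to the Lipschitz drifts $b_n(r)=b((r\wedge n)\vee(-n))$.

\begin{lemma}\label{comp}
If $f\le g$, then $u^f\le u^g$. For all $f,g\in E$,
\begin{equation}\label{L1}
\EE|u^f(t,x)-u^g(t,x)|\le e^{Lt}P_t|f-g|(x).
\end{equation}
\end{lemma}

\begin{proof}
Comparison holds for Lipschitz coefficients \cite{Sh} and passes to the limit. For \eqref{L1} we argue as in \cite{SZZ}. Replacing $f,g$ by $f\wedge g,f\vee g$, we may assume $f\le g$. In the mild form for $u^g-u^f$ with the semigroup $e^{Lt}P_t$, the drift is nonpositive. Now take expectations.
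\end{proof}

The central quantities of the paper are
\[
\Phi_t(f)=\EE u^f(t,0),\qquad m(t)=\sup_{f,g\in E}\big(\Phi_t(g)-\Phi_t(f)\big).
\]
The functional $\Phi_t$ is increasing. The function $m$ is nonincreasing by the Markov property, and $m(1)\le C$ by Lemma \ref{local}. By comparison and translation invariance,
\begin{equation}\label{mt}
\sup_{f,g,x}\EE|u^f(t,x)-u^g(t,x)|=m(t).
\end{equation}

\section{A finite-time criterion}

In this section we reduce exponential mixing to a bound on $m$ at a single time.

\begin{theorem}\label{crit}
\begin{itemize}
\item[(i)] There are $c_*,T_*>0$, depending only on upper bounds for $L$ and $L_\sigma$, such that \eqref{eq} is exponentially contracting if and only if
\begin{equation}\label{cond}
T\,m(T)\le c_*\sigma_*\qquad\text{for some }T\ge T_*.
\end{equation}
\item[(ii)] In that case there is a unique invariant measure $\mu$ on $E$. For all $p\ge1$ and $\lambda>0$, the Wasserstein distance on $L^p_\lambda$ satisfies
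\[
\sup_{f\in E}W_p\big(\mathcal L(u^f(t)),\mu\big)\le C_{p,\lambda}e^{-\gamma t/(2p)},\qquad t\ge1.
\]
\item[(iii)] Among the pairs $(b,\sigma)$ satisfying (H1)--(H3) with given constants, the exponentially contracting ones form an open set for locally uniform convergence.
\end{itemize}
\end{theorem}

The proof uses the following lemma, which turns an oscillation bound into a Lipschitz bound.

\begin{lemma}\label{grad}
There is $k=k(L,L_\sigma)$ such that for $T\ge1$ and $f\le g$ in $E$,
\[
\Phi_{2T}(g)-\Phi_{2T}(f)\le\Big(\frac{k\,m(T)}{\sigma_*}+e^{-T}\Big)\|g-f\|_{L^1(\R)}.
\]
\end{lemma}

\begin{proof}
Let $\alpha=L+1+L_\sigma^4$, $k=L+\alpha$ and $w_0=g-f\in L^1(\R)$. We have to bound $\EE\Phi_T(u^g(T))-\EE\Phi_T(u^f(T))$. The functional $\Phi_T$ is bounded, and it is Lipschitz on $L^1_1$ by \eqref{L1}. Keeping $\Phi_T$ fixed and using Lemma \ref{stab}, we may therefore assume that the drift acting during $[0,T]$ is one of the Lipschitz functions $b_n$.

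Let $u=u^f$. Let $\tilde u$ start from $g$ and solve the equation with the additional drift $-k(\tilde u-u)$. Then $w=\tilde u-u$ solves an equation with Lipschitz coefficients which vanish at $w=0$, so $w\ge0$ by \cite{Sh}. By (H2),
\[
0\le w(t,x)\le e^{-\alpha t}P_tw_0(x)+\int_0^t\!\!\int_\R e^{-\alpha(t-s)}p_{t-s}(x-y)\big(\sigma(\tilde u)-\sigma(u)\big)W(ds,dy).
\]
Hence $\EE\|w(t)\|_{L^1}\le e^{-\alpha t}\|w_0\|_{L^1}$. Moreover $\int_0^\infty e^{-2\alpha t}\|p_t\|_{L^2}^2dt=(8\alpha)^{-1/2}$, so
\[
I:=\EE\int_0^T\|w(t)\|_{L^2}^2dt\le(8\alpha)^{-1/2}\Big(\|w_0\|_{L^1}^2+\EE\int_0^T\|\sigma(\tilde u)-\sigma(u)\|_{L^2}^2dt\Big).
\]
The last expectation is finite because $|\sigma(\tilde u)-\sigma(u)|^2\le\sigma^*L_\sigma w$, and it is at most $L_\sigma^2I$. By the choice of $\alpha$, we get $I\le\|w_0\|_{L^1}^2$.

The process $\tilde u$ solves \eqref{eq} with the noise shifted by $-kw/\sigma(\tilde u)$. Stop the shift when its $L^2$ norm reaches a level $R$, apply Girsanov's theorem and Pinsker's inequality, and let $R\to\infty$. This shows that the laws of $\tilde u(T)$ and $u^g(T)$ are at total variation distance at most $k\sqrt I/\sigma_*$. Thus
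\[
\EE\Phi_T(u^g(T))-\EE\Phi_T(\tilde u(T))\le k\sigma_*^{-1}m(T)\|w_0\|_{L^1}.
\]
Finally, \eqref{L1} gives $\EE\Phi_T(\tilde u(T))-\EE\Phi_T(u(T))\le e^{LT}\EE\|w(T)\|_{L^1}\le e^{-T}\|w_0\|_{L^1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
(i) Necessity follows from \eqref{ec2} and \eqref{mt}. Conversely, let $R=T\sqrt{8L+4}$. Take a continuous $\chi$ with $\mathbf 1_{[-R,R]}\le\chi\le\mathbf 1_{[-R-1,R+1]}$. For $f\le g$, put $h=f+\chi(g-f)$. Applying Lemma \ref{grad} to $(f,h)$ and \eqref{L1} to $(h,g)$ gives
\[
\Phi_{2T}(g)-\Phi_{2T}(f)\le\int_\R K(g-f),\qquad K=\Big(\frac{k\,m(T)}{\sigma_*}+e^{-T}\Big)\chi+e^{2LT}(1-\chi)p_{2T}.
\]
The second term has integral at most $2e^{-T}$. So \eqref{cond}, with suitable $c_*$ and $T_*$, implies $\int K\le\frac14$. Then $\int K(y)e^{\lambda_0|y|}dy\le\frac12$ for some $\lambda_0>0$.

By translation invariance and the Markov property, $\bar w=\EE(u^g-u^f)$ satisfies
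\[
\bar w(t+2T,x)\le\int_\R K(y)\bar w(t,x+y)\,dy.
\]
Thus both $\sup_x\bar w$ and $\|\bar w\|_{L^1_\lambda}$, for $\lambda\le\lambda_0$, are at least halved in time $2T$. Together with \eqref{L1} and $m(1)\le C$, this proves \eqref{ec1} and \eqref{ec2} for ordered data. For general data, use $f\wedge g$ and $f\vee g$.

(ii) By Lemma \ref{local}, the H\"older continuity of $z$ and interior regularity for $v$, the laws of $u^0(t)$, $t\ge2$, are tight in $E$. By \eqref{ec2} they are Cauchy for $W_1$ on $L^1_{\lambda_0}$, and by \eqref{ec1} their limit $\mu$ is invariant. The Cauchy--Schwarz inequality, \eqref{ec2} and Lemma \ref{local} give $\EE|u^f(t,x)-u^g(t,x)|^p\le C_pe^{-\gamma t/2}$. Integrating over $x$ and over $g\sim\mu$ proves the estimate, and with it uniqueness.

(iii) By Lemma \ref{local} and \eqref{L1}, for constant initial values $\pm M$,
\[
m(T)\le\Phi_{T-1}(M)-\Phi_{T-1}(-M)+Ce^{LT-cM^2},
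\]
uniformly in the class considered. At an exponentially contracting pair, choose $T\geq T_*$ and then $M$ so that the right side is less than $c_*\sigma_*/T$. By Lemma \ref{stab}, the right side is continuous in $(b,\sigma)$.
\end{proof}

\section{Small multiplicative noise}

In this section we fix $b$ and $\sigma$ and consider
\begin{equation}\label{eqe}
du=\tfrac12\partial_{xx}u\,dt+b(u)\,dt+\eps\sigma(u)\,W(dt,dx).
\end{equation}
To state the condition for the Allen--Cahn drift, let $\varphi(x)=\tanh x$ be its standing front. Let $G_t(x,y)$ be the kernel of the semigroup $G_t$ generated by $\frac12\partial_{xx}+1-3\varphi^2$. Set
\[
\mathsf k(t,y)=\frac94\int_\R\varphi(x)\varphi'(x)G_t(x,y)^2dx,
\]
and
\begin{equation}\label{kappa}
\kappa(\sigma)=\int_0^\infty\!\!\int_0^\infty\mathsf k(t,y)\big[\sigma(\tanh y)^2-\sigma(-\tanh y)^2\big]dy\,dt.
\end{equation}
Lemma \ref{phase} below shows that $\mathsf k$ is integrable and that $\mathsf k(t,y)>0$ for $y>0$. Hence $\kappa(\sigma)\neq0$ for an open and dense set of coefficients $\sigma$, which includes every $\sigma$ that is strictly monotone on $[-1,1]$.

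\begin{theorem}\label{small}
Suppose that one of the following holds.
\begin{itemize}
\item[(i)] $V$ has a unique global minimizer $a$, the drift $b$ is $C^1$ near $a$, and $b'(a)<0$.
\item[(ii)] $b(u)=u-u^3$ and $\kappa(\sigma)\ne0$. In this case put $a=-\operatorname{sign}\kappa(\sigma)$.
\end{itemize}
Then \eqref{eqe} is exponentially contracting for all sufficiently small $\eps>0$. In particular, it has a unique invariant measure $\mu_\eps$ and is exponentially mixing in the sense of Theorem \ref{crit}(ii). The one-point marginal of $\mu_\eps$ converges to $\delta_a$ as $\eps\to0$.
\end{theorem}

We call a quantity \emph{polynomial} if it is bounded by a fixed power of $1/\eps$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(\eps^n)$ for every $n$, uniformly in the initial values under consideration. In both cases of the theorem there is $\beta\in(0,1]$ such that, for all small $r_0>0$,
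\begin{equation}\label{beta}
b(r)-b(s)\le-\beta(r-s),\qquad a-r_0\le s\le r\le a+r_0.
\end{equation}
Fix such an $r_0$. The following property says that a droplet of the phase $a$ grows, whatever surrounds it.

\medskip
\noindent\textbf{(G)} There are a constant $r\in(0,r_0)$, a polynomial $\ell\ge1$ and a polynomial integer $\tau\ge2$ with the following property. If $f\in E$ and $|f-a|\le r$ on $[-\ell,\ell]$, then w.o.p.
\[
|u^f(\tau)-a|\le r/2\ \text{ on }[-2\ell,2\ell],\qquad|u^f-a|\le r_0/2\ \text{ on }[0,\tau]\times[-\ell/2,\ell/2].
\]

\begin{proposition}\label{drop}
Suppose that \eqref{beta} and (G) hold. Then for small $\eps$, equation \eqref{eqe} is exponentially contracting and $\mu_\eps\{f:|f(0)-a|>r_0\}\le3\eps$.
\end{proposition}

\begin{proof}
We may assume $a=0$. We shall show that a droplet appears by a time of order $e^K$, and that a long interval then stays in the phase $0$ except with probability much smaller than $e^{-K}$. The proof has four steps.

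\textbf{Step 1.} There is a polynomial integer $K\ge\eps^{-2}$ such that for all $f\in E$,
\begin{equation}\label{seed}
\PP\big(|u^f(2)|\le r\text{ on }[-\ell,\ell]\big)\ge e^{-K/2}.
\end{equation}

Let $\chi$ be smooth, with $\mathbf 1_{[-\ell-1,\ell+1]}\le\chi\le\mathbf 1_{[-\ell-2,\ell+2]}$, and let $\psi(s)=(4s/r\wedge1)\vee(-1)$. By Girsanov's theorem there is a measure $\mathbb Q$ under which $u$ has the additional drift $-\Lambda\chi(x)\psi(u)$ on $[0,2]$. It satisfies $\EE(d\mathbb Q/d\PP)^2\le\exp(C\Lambda^2\ell/\eps^2)$.

Define $z$ and $v$ using the $\mathbb Q$-white noise. By \eqref{tail}, with $\mathbb Q$-probability at least $\frac12$ we have $|z|\le r/4$ on $[0,2]\times[-\ell-2,\ell+2]$. The additional drift points towards $0$. So on this event the proof of Lemma \ref{local} gives $|v|\le M$ on $[1,2]\times[-\ell-1,\ell+1]$, with $M$ independent of $\Lambda$. If $\Lambda$ is a large constant and $|x_0|\le\ell$, then
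\[
r/2+M(2-t)+M(x-x_0)^2
\]
is a supersolution for $\pm v$ on $[1,2]\times[x_0-1,x_0+1]$. Hence the event in \eqref{seed} has $\mathbb Q$-probability at least $\frac12$. The Cauchy--Schwarz inequality gives \eqref{seed} with $K=\lceil C\ell/\eps^2\rceil$.

\textbf{Step 2.} We show that droplets rarely fail to grow.

Call $(n,j)\in\mathbb N\times\mathbb Z$ \emph{good} if $|u(n\tau)|\le r$ on $j\ell+[-\ell,\ell]$. A good site \emph{fails} unless
\begin{equation}\label{succ}
\begin{aligned}
&|u((n+1)\tau)|\le r&&\text{on }j\ell+[-2\ell,2\ell],\\
&|u|\le r_0&&\text{on }[n\tau,(n+1)\tau]\times(j\ell+[-\ell/2,\ell/2]).
\end{aligned}
\end{equation}
With a large constant $C_1$, define the polynomial quantities
\[
d=\lceil C_1(\tau+\ell+K)\rceil,\qquad N=10K(2d+1),\qquad k=\lceil N/\eps\rceil,\qquad D=k\tau.
\]
Let $J=\{j\in\mathbb Z:|j|\le D\}$, and let $\phi_n$ be the number of $j\in J$ for which $(n,j)$ fails. We claim that for every $n$ and $f$,
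\begin{equation}\label{few}
\PP(\phi_n+\dots+\phi_{n+k-1}>N)\le e^{-10K}.
\end{equation}

Let $\hat u_{n,j}$ start from $u(n\tau)$ at time $n\tau$, with the noise restricted to $j\ell+[-d,d]$. By Lemma \ref{stab}, it is within $r/4$ of $u$ on the sets in \eqref{succ}, except with conditional probability at most $C\ell e^{C\tau+\ell-d/2}\le e^{-20K}$. Let $\hat F_{n,j}$ be the event that $(n,j)$ is good and that $\hat u_{n,j}$ violates \eqref{succ} with the thresholds $3r/4$ and $3r_0/4$. By (G),
\[
\PP(\hat F_{n,j}\mid\mathcal F_{n\tau})\le p,
\]
where $p$ is smaller than every power of $\eps$. A failure of $(n,j)$ implies $\hat F_{n,j}$, up to an event of probability $e^{-20K}$.

The events $\hat F_{n,j}$ are $\mathcal F_{(n+1)\tau}$-measurable. For $j$ in one residue class modulo $2d+1$, they are conditionally independent given $\mathcal F_{n\tau}$. Among more than $N$ sites, at least $10K$ have $j$ in the same class. So the probability in \eqref{few} is at most
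\[
(k|J|p)^{10K}+k|J|e^{-20K}.
\]
Since $k|J|$ is polynomial, \eqref{few} follows for small $\eps$.

\textbf{Step 3.} Let $n_*=\lceil e^K\rceil$. We claim that for every $f$, the following holds with probability at least $1-e^{-8K}$. Among any $k$ consecutive steps $n\in[n_*,4n_*]$, all but at most $2N$ satisfy
\begin{equation}\label{calm}
|u|\le r_0\quad\text{on }[n\tau,(n+1)\tau]\times[-D,D].
\end{equation}

Let $h_n$ be the number of $j\in J$ for which $(n,j)$ is not good. A good site which does not fail makes itself and its two neighbours good at the next step. Therefore
\begin{equation}\label{queue}
h_{n+1}\le(h_n+\phi_n-1)^+\qquad\text{whenever }h_n+\phi_n<|J|.
\end{equation}
By \eqref{seed}, the site $(n+1,0)$ is good with conditional probability at least $e^{-K/2}$ given $\mathcal F_{n\tau}$. By (G), the following $|J|$ steps have no failure in $J$ with conditional probability at least $\frac12$. If both events occur, then $h$ reaches $0$. Repeating this trial, we find that $h_{n_0}=0$ for some $n_0\le n_*$, except with probability $\exp(-e^{K/3})$. By \eqref{few}, we may also assume that every run of $k$ steps starting at or before $4n_*$ contains at most $N$ failures. The total exceptional probability is at most $e^{-8K}$.

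Since $k\ge N$ and $2N<|J|$, induction in \eqref{queue} gives
\[
h_n\le\max_{n_0\le i\le n}\Big(\sum_{l=i}^{n-1}\phi_l-(n-i)\Big)\le N,\qquad n_0\le n\le4n_*.
\]
Summing \eqref{queue} over a run of $k$ steps shows that $h_n+\phi_n>0$ for at most $2N$ of them. All other steps satisfy \eqref{calm}.

\textbf{Step 4.} We verify the criterion \eqref{cond}.

Let $f\le g$, $w=u^g-u^f$ and $t=n\tau$ with $n_*\le n\le3n_*$. Let $\rho$ be the probability density proportional to $1/\cosh(\sqrt\beta x)$, so that $\rho''\le\beta\rho$. Put
\[
X_s=\int_\R w(s)\rho,\qquad Y_s=\int_{|x|>D}w(s)\rho.
\]
Let $\vartheta_s=-\beta$ if $|u^f(s)|,|u^g(s)|\le r_0$ on $[-D,D]$, and let $\vartheta_s=L$ otherwise. Testing the equation against $\rho$ and using \eqref{beta} and (H2), we obtain
\[
dX_s\le(\vartheta_s+\beta/2)X_s\,ds+(L+\beta)Y_s\,ds+dM_s,
\]
where $M$ is a square-integrable martingale.

Let $A_s=\int_t^s(\vartheta+\beta/2)$. For $s\in[t,t+D]$ we have $e^{-A_s}\le e^{\beta D/2}$ and $\EE Y_s\le Ce^{-\beta D}m(t)$. Hence
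\[
\EE\big[e^{-A_{t+D}}X_{t+D}\big]\le m(t)+CDe^{-\beta D/2}m(t)\le2m(t).
\]
If the event of Step 3 holds for both solutions, then
\[
A_{t+D}\le-\beta D/2+4N\tau(L+\beta)\le-\beta D/4.
\]
On the complement we use the Cauchy--Schwarz inequality and Lemma \ref{local}. This gives $\EE X_{t+D}\le2e^{-\beta D/4}m(t)+Ce^{-4K}$. By \eqref{L1} and $p_1\le C\rho$, we also have $\EE w(t+D+1,0)\le C\,\EE X_{t+D}$. Taking the supremum over $f\le g$, we conclude that for small $\eps$,
\[
m((n+k+1)\tau)\le\tfrac12m(n\tau)+Ce^{-4K},\qquad n_*\le n\le3n_*.
\]
For $T=3n_*\tau$, iteration gives $m(T)\le Ce^{-4K}$. Therefore $Tm(T)\le C\tau e^{-3K}\le c_*\eps\sigma_*$, and Theorem \ref{crit} applies.

Finally, Step 3 applied to the stationary solution gives $\mu_\eps\{|f(0)|>r_0\}\le2N/k+e^{-8K}\le3\eps$.
\end{proof}

Since $r_0$ is arbitrarily small, Theorem \ref{small} follows once (G) is verified.

\begin{proof}[Proof of Theorem \ref{small}(i)]
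Assume $a=0$. We use the sliding argument of \cite{AW}. Choose $r\in(0,r_0/8)$ so small that $V(s)>V(2r)$ for $s>2r$ and $V(s)>V(-2r)$ for $s<-2r$. Let $\psi$ solve
\[
\tfrac12\psi''+b(\psi)=0,\qquad\psi(0)=2r,\quad\psi'(0)=0.
\]
Then $(\psi')^2=4(V(\psi)-V(2r))$. Since $V(s)\ge cs^{q+1}$ for large $s$, the function $\psi\geq 2r$ blows up at two finite points $\pm\ell_+$. Define $\ell_-$ in the same way from the value $-2r$, and put $\ell=2\max(\ell_+,\ell_-,1)$.

Let $|f|\le r$ on $[-\ell,\ell]$. Then $S_tf\le\psi(\cdot-y)$ for all $|y|\le\ell/2$, so $S_tf\le2r$ on $[-\ell/2,\ell/2]$ for all $t$. By Lemma \ref{local}, $S_1f\le\psi\wedge M$ for a constant $M$ with $b(M)<0$. Since $\psi\wedge M$ is a supersolution, $S_t(\psi\wedge M)$ decreases locally uniformly to a stationary solution $\psi_\infty$ with $0\le\psi_\infty\le\psi\wedge M$.

The bounded solution $\psi_\infty$ cannot touch a translate of $\psi$ from below, by uniqueness for the ordinary differential equation. Sliding $\psi$ along the line gives $\psi_\infty\le2r$. Then $\psi_\infty$ is bounded and convex by \eqref{beta}, hence constant, hence zero. The lower bounds are symmetric.

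Thus there is an integer $\tau\ge2$, independent of $f$, with $|S_\tau f|\le r/4$ on $[-2\ell,2\ell]$. By \eqref{path}, the supremum of $|u^f(t)-S_tf|$ over $[0,\tau]\times[-2\ell,2\ell]$ is $O(\eps)$ in every $L^p(\Omega)$, uniformly in $f$. This proves (G).
\end{proof}

For the rest of this section $b(u)=u-u^3$. Droplets now do not grow under $S_t$, and we have to extract a drift of order $\eps^2$ from the noise.

Let $X$ be the space of bounded uniformly continuous functions, with the supremum norm $\|\cdot\|$. Put $\varphi_\xi=\varphi(\cdot-\xi)$, $\mathcal M=\{\varphi_\xi:\xi\in\R\}$ and $\Pi h=\frac34\langle h,\varphi'\rangle\varphi'$. We use two classical facts; see \cite{FM} and \cite[Chapter 5]{He}.
\begin{itemize}
\item[(F1)] The operator $G_t-\Pi=G_t(1-\Pi)$ has norm at most $Ce^{-5t/4}$ on $X$ and on $L^2(\R)$.
\item[(F2)] If $f\in X$ and $\limsup_{-\infty}f<0<\liminf_{+\infty}f$, then $S_tf$ converges in $X$ to a point of $\mathcal M$.
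\end{itemize}

\begin{lemma}\label{phase}
\begin{itemize}
\item[(i)] On a tube $\{f\in X:\dist(f,\mathcal M)<\delta_0\}$ there is a function $\zeta$, with bounded derivatives of orders one to three, such that $\|S_tf-\varphi_{\zeta(f)}\|\le Ce^{-t}\dist(f,\mathcal M)$. Moreover,
\begin{equation}\label{der}
D\zeta(\varphi)[h]=-\tfrac34\langle h,\varphi'\rangle,\qquad\tfrac12D^2\zeta(\varphi)[h,h]=\tfrac94\int_0^\infty\langle\varphi\varphi',(G_th)^2\rangle\,dt.
\end{equation}
\item[(ii)] The function $\mathsf k$ is integrable on $(0,\infty)\times\R$, odd in $y$, and positive for $y>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $\mathcal N=b(\varphi_\xi+v)-b(\varphi_\xi)-b'(\varphi)v$. Consider the system
\begin{gather*}
v(t)=G_t(1-\Pi)(f-\varphi_\xi)+\int_0^tG_{t-s}(1-\Pi)\mathcal N\,ds-\int_t^\infty\Pi\mathcal N\,ds,\\
\Pi(f-\varphi_\xi)+\int_0^\infty\Pi\mathcal N\,ds=0,
\end{gather*}
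for $\xi\in\R$ and $v$ with $\sup_te^t\|v(t)\|<\infty$. A solution satisfies $S_tf=\varphi_\xi+v(t)$. By (F1) the system is smooth in $(f,\xi,v)$. Its derivative in $(\xi,v)$ at $(\varphi,0,0)$ is invertible. The implicit function theorem defines $\zeta(f)=\xi$ near $\varphi$, and translation invariance extends it to a tube.

Now differentiate the identities $\zeta\circ S_t=\zeta$ and $\zeta(\varphi_\xi)=\xi$ at $\varphi$. At first order they give $D\zeta=D\zeta\circ\Pi$ and $D\zeta[\varphi']=-1$, which is the first formula. At second order they give
\[
D^2\zeta[h,h]=D^2\zeta[G_th,G_th]+\tfrac92\int_0^t\langle\varphi\varphi',(G_sh)^2\rangle\,ds,\qquad D^2\zeta[\varphi',\varphi']=-D\zeta[\varphi'']=0.
\]
Letting $t\to\infty$ proves the second formula.

(ii) For $t\le1$, the bound $G_t\le ep_t$ gives $\int|\mathsf k(t,y)|dy\le Ct^{-1/2}$. For $t\ge1$, (F1) shows that $G_t(x,\cdot)$ is within $Ce^{-t}$ of $\frac34\varphi'(x)\varphi'$ in $L^2$, uniformly in $x$. Since $\int\varphi(\varphi')^3=0$, it follows that $\int|\mathsf k(t,y)|dy\le Ce^{-t}$. Oddness follows from $G_t(-x,-y)=G_t(x,y)$. Finally,
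\[
\mathsf k(t,y)=\frac94\int_0^\infty\varphi(x)\varphi'(x)\big[G_t(x,y)^2-G_t(-x,y)^2\big]dx.
\]
For $x,y>0$, the difference $G_t(x,y)-G_t(-x,y)$ is the Dirichlet kernel on the half-line, which is positive.
\end{proof}

Fix $t_1\geq1$ so large that $S_{t_1}$ at least halves the distance to $\mathcal M$ near $\mathcal M$, and the distance to the constant $-1$ near $-1$.

\begin{lemma}\label{drift}
Let the noise be restricted to $I=[-\eps^{-5},\eps^{-5}]$, and put $e(t)=u^f(t)-S_tf$. For fixed $t_0$ and $p$,
\begin{equation}\label{err}
\Big\|\sup_{t\le t_0}\|e(t)\|\Big\|_p\le C\eps^{9/10},\qquad f\in E.
\end{equation}
In particular, the event $\mathcal G=\{\sup_{t\le t_1}\|e(t)\|\le\eps^{4/5}/4\}$ holds w.o.p. Moreover,
\[
\EE\big[(\zeta(u^f(t_1))-\zeta(f))\mathbf 1_{\mathcal G}\big]=\kappa(\sigma)t_1\eps^2+o(\eps^2),
\]
uniformly over $f\in X$ with $\dist(f,\mathcal M)\le\eps^{4/5}$ and $|\zeta(f)|\le\eps^{-4}$.
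\end{lemma}

\begin{proof}
Consider a stochastic convolution, with kernel $p_t$ or $G_t$, of an integrand $\theta$ supported in $I$. Summing Kolmogorov's estimate over unit intervals, its supremum over $[0,t_0]\times\R$ has $L^p$ norm at most $C_p|I|^{1/p}\sup\|\theta\|_p$ for large $p$. We may take $p$ so large that $|I|^{1/p}\le2\eps^{-1/10}$. Together with \eqref{path}, this proves \eqref{err}.

For the last assertion, translate so that $\zeta(f)=0$. The translated interval $I$ still contains $[-\eps^{-4},\eps^{-4}]$. Put $\bar u=S_tf$, so that $\|\bar u-\varphi\|\le C\eps^{4/5}$. Then
\[
e(t)=-\int_0^tG_{t-s}\big[3(\bar u^2-\varphi^2)e+3\bar ue^2+e^3\big]ds+\eps\int_0^t\!\!\int_IG_{t-s}(\cdot,y)\sigma(u)W(ds,dy).
\]
Let $Z(t)=\int_0^t\int_IG_{t-s}(\cdot,y)\sigma(\varphi(y))W(ds,dy)$. The last display gives $\sup_{t\le t_1}\|e-\eps Z\|=O(\eps^{17/10})$ in every $L^p(\Omega)$. Taking expectations in the same display and using Gronwall's inequality, we first get $\|\EE e\|=O(\eps^{9/5})$, and then
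\[
\EE e(t_1)=-3\eps^2\int_0^{t_1}G_{t_1-s}\big[\varphi\,\EE Z(s)^2\big]ds+O(\eps^{13/5}).
\]
Expand $\zeta$ to second order at $\bar u(t_1)$, where $\zeta=0$, and use \eqref{der}. Up to $O(\eps^{13/5})$, the expectation in the lemma equals
\[
\frac94\eps^2\Big(\int_0^{t_1}\langle\varphi\varphi',\EE Z(s)^2\rangle\,ds+\int_0^\infty\langle\varphi\varphi',\EE(G_tZ(t_1))^2\rangle\,dt\Big).
\]
Put $H(t)=\int_I\mathsf k(t,y)\sigma(\varphi(y))^2dy$. By the It\^o isometry, $\frac94\langle\varphi\varphi',\EE(G_tZ(s))^2\rangle=\int_t^{t+s}H$. So the last display equals
\[
\eps^2\int_0^\infty H(t)\big[(t_1-t)^++t\wedge t_1\big]dt=\eps^2t_1\int_0^\infty H(t)\,dt.
\]
By Lemma \ref{phase}(ii), $\int_0^\infty H\to\kappa(\sigma)$ as $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}(ii)]
Replacing $u$ by $-u$ if necessary, assume $\kappa=\kappa(\sigma)>0$, so that $a=-1$. Let $r=r_0/10$, $\ell=\lceil\eps^{-4}\rceil$ and $\tau_0=\lceil\eps^{-3}\rceil$. We claim that if $\ell\le R\le2\ell$ and $|f+1|\le r$ on $[-R,R]$, then w.o.p.
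\[
|u(\tau_0)+1|\le r/2\ \text{ on }[-R-1,R+1],\qquad|u+1|\le5r\ \text{ on }[0,\tau_0]\times[-\ell/2,\ell/2].
\]
Applying the claim $\ell$ times gives (G) with $\tau=\ell\tau_0$. By reflection it suffices to prove the claim for $x\ge0$. After a translation, we have $|f+1|\le r$ on $[-2R,0]$. We need the first bound on $[-R,1]$, and it is enough to prove the second on $[-R,-\ell/2]$.

\textbf{Step 1.} We reduce the problem to a single front.

By Lemma \ref{stab}, we may restrict the noise to $[-\eps^{-5},\eps^{-5}]$. The constant $-1+r$ is a supersolution, the constant $-1-r$ is a subsolution, and (H2) holds with $L=1$, $c_0=\frac14$, $q=3$. The maximum principle therefore gives
\begin{equation}\label{bar}
|S_tf(x)+1|\le r+2e^t\Big(\frac1{|x|}+\frac1{x+2R}\Big),\qquad-2R<x<0.
\end{equation}
Together with \eqref{err}, this settles the times $t\le1$.

By Lemma \ref{local}, $\|S_1f\|\le M-1$ for a constant $M\ge2$. Let $g_\pm$ be equal to $-1\pm2r$ on $(-\infty,-30/r-1]$, equal to $\pm M$ on $[-30/r,\infty)$, and affine in between. By \eqref{bar} and \eqref{err}, w.o.p. we have $\|u(1)\|\le M$, and $g_-\le u(1)\le g_+$ on $[-3R/2,\infty)$.

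Replace $u(1)$ by $(u(1)\wedge g_+)\vee g_-$. By Lemma \ref{stab}, this changes the solution on $[1,\tau_0]\times[-R,1]$ by at most $CRe^{C\tau_0-R/4}$ in the mean supremum norm, which is negligible. By comparison, it remains to bound $u^{g_-}$ from below and $u^{g_+}$ from above during a time $\tau_0-1$.

\textbf{Step 2.} We follow the front.

We have $S_tg_-\to-1$ in $X$, and $S_tg_+$ converges to a point of $\mathcal M$ by (F2). Fix a large $t_0$. For $t\le t_0$ and $x\le-\ell/2$, the barrier in \eqref{bar} and \eqref{err} give $|u^{g_\pm}+1|\le3r$ w.o.p.

Put $s_n=t_0+nt_1$. W.o.p., the event $\mathcal G$ of Lemma \ref{drift} occurs for both solutions on every interval $[s_n,s_{n+1}]$ with $s_n\le\tau_0$. The distances $\|u^{g_-}(s_n)+1\|$ and $\dist(u^{g_+}(s_n),\mathcal M)$ then satisfy the recursion
\[
d_{n+1}\le\tfrac12d_n+\tfrac14\eps^{4/5}.
\]
If $t_0$ is large, both distances stay below $r$ at all times in $[t_0,\tau_0]$. After $O(\log(1/\eps))$ steps we have $d_n\le\eps^{4/5}$. This gives the required lower bounds.

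Let $\zeta_n=\zeta(u^{g_+}(s_n))$, frozen from the first step at which $\mathcal G$ does not occur. Its increments are bounded by $C\eps^{4/5}$, so $|\zeta_n|\le\eps^{-4}$. By Lemma \ref{drift}, after the initial steps and before freezing, their conditional means are at least $\kappa t_1\eps^2/2$. Azuma's inequality bounds the probability of a martingale deviation $\frac12\eps^{-9/10}$ within $\tau_0$ steps by $2\exp(-c\eps^{-2/5})$. Hence, w.o.p.,
\[
\zeta_n\ge\tfrac12\kappa\eps^2nt_1-\eps^{-9/10}\qquad\text{whenever }s_n\le\tau_0.
\]
The front therefore always stays far to the right of $-\ell/2$, and it ends to the right of $\kappa/(3\eps)$. Consequently $u^{g_+}\le-1+3r$ for $x\le-\ell/2$ throughout, and $u^{g_+}(\tau_0-1,x)\le-1+o(1)$ for $x\le1$. This proves the claim.
\end{proof}

\section{Nearly additive noise}

In this section neither the potential nor the strength of the noise is restricted.

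\begin{theorem}\label{add}
Let $b$ satisfy (H1) and (H2), and let $\sigma_0,L_\sigma>0$. There is $\delta>0$ such that \eqref{eq} is exponentially contracting for every $L_\sigma$-Lipschitz $\sigma$ with $\sup|\sigma-\sigma_0|\le\delta$.
\end{theorem}

\begin{proof}
By Theorem \ref{crit}(iii), it suffices to treat $\sigma\equiv\sigma_0$. For an integer $\ell\ge3$, consider the equation on $I_\ell=[-\ell,\ell]$ with Dirichlet boundary values $\mathbf a\in\R^2$. Let $\mu_\ell^{\mathbf a}$ be the law of the Brownian bridge $\phi$ with variance parameter $\sigma_0^2$ and endpoints $\mathbf a$, weighted by $\exp(-2\sigma_0^{-2}\int_{I_\ell}V(\phi))$ and normalized. This measure is invariant for the Dirichlet problem; see \cite{RV}. Since the noise is additive, solutions can be compared pathwise by the maximum principle.

\textbf{Step 1.} Let $\bar\mu_\ell$ be the mean of $\phi(0)$ under $\mu_\ell^{\mathbf 0}$. We show that
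\begin{equation}\label{space}
\sup_{\mathbf a}\Big|\int\phi(0)\,d\mu_\ell^{\mathbf a}-\bar\mu_\ell\Big|\le Ce^{-c\ell}.
\end{equation}

Lemma \ref{local}, applied to the stationary solution, shows that $\phi(x)$ has Gaussian tails uniformly in $\ell$, $\mathbf a$ and $|x|\le\ell-1$. The pairs $Y_j=(\phi(-j),\phi(j))$, $j=\ell,\dots,1$, form a Markov chain, and given $Y_j$ the law inside $I_j$ is $\mu_j^{Y_j}$. So there is a fixed square $B$ with $\PP(Y_{j-1}\in B\mid Y_j)\ge\frac12$.

Given $Y_{j-1}=y$, the density of $Y_{j-2}$ at $x$ is proportional to $k(y_1,x_1)k(y_2,x_2)Z_{j-2}(x)$. Here $k$ is the continuous positive Feynman--Kac kernel of a unit interval, and $Z_{j-2}$ is that of $I_{j-2}$. For $y\in B$ this law gives mass at least $\frac12$ to $B$. It therefore dominates a fixed multiple of the probability measure proportional to $\mathbf 1_BZ_{j-2}\,dx$. Thus every two steps of the chain satisfy Doeblin's condition with the same constant. Since $\EE[\phi(0)\mid Y_1]$ is bounded, \eqref{space} follows.

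\textbf{Step 2.} We show that $m(t)\to0$.

Take $\mathbf a=(M,M)$, and let $F_n(\phi)$ be the mean at $(n,0)$ of the Dirichlet solution started from $\phi$. The functional $F_n$ is increasing, and $\osc F_1\le C$. Choose $\Lambda$ so large that the solution of $\dot y=Ly-c_0y^q-\Lambda$ goes from $+\infty$ to $0$ within time $1$. By (H2), a Dirichlet solution with the additional drift $-\Lambda$ lies below every unperturbed one at time $1$, whatever their initial values.

This additional drift is a deterministic shift of the noise on $[0,1]\times I_\ell$. It changes the law by at most some $\theta_\ell<1$ in total variation, independently of $M$. Hence $\osc F_{n+1}\le\theta_\ell\osc F_n$, and by \eqref{space},
\[
F_n\le\bar\mu_\ell+Ce^{-c\ell}+C\theta_\ell^{n-1}.
\]
Fix $f$. On the event $\{u^f\le M\text{ on }[0,n]\times I_\ell\}$, the solution $u^f$ lies below the Dirichlet solution started from $M$. Letting $M\to\infty$ and using Lemma \ref{local}, we obtain the same upper bound for $\Phi_n(f)$. With the symmetric lower bound, $\limsup_nm(n)\le Ce^{-c\ell}$ for every $\ell$.

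\textbf{Step 3.} We obtain a rate by the argument of \cite{MO}.

Fix $f$ and $t\ge1$, and put $u=u^f$. Let $\bar u$ be a stationary Dirichlet solution with boundary values $(M,M)$ and with $\bar u(0)$ independent of $W$. Take a continuous $\chi$ with $\mathbf 1_{I_\ell}\le\chi\le\mathbf 1_{I_{\ell+1}}$. Let $\tilde u$ solve \eqref{eq} from $f\wedge\min\bar u(0)$ until time $t$, and then restart it from $\chi\tilde u(t)+(1-\chi)u(t)$. Then $\tilde u\le u$ at all times. By Lemma \ref{grad} and \eqref{mt},
\[
\EE\big[u(3t,0)-\tilde u(3t,0)\big]\le C\ell\,\big(m(t)+e^{-t}\big)m(t).
\]
The restart does not change $\tilde u$ on $I_\ell$. So $\tilde u\le\bar u$ on the event $\{u\le M\text{ on }[0,3t]\times I_\ell\}$. Let $M\to\infty$, use \eqref{space}, and argue symmetrically from below. For $\bar m(t)=m(t)+e^{-t}$ we obtain
\[
\bar m(3t)\le C\ell\,\bar m(t)^2+Ce^{-c\ell}.
\]
Take $\ell$ to be a large multiple of $\log(1/\bar m(t))$. By Step 2, $\bar m(3t)\le\bar m(t)^{3/2}$ for all large $t$. Thus $m$ decays faster than every power of $t$, and \eqref{cond} holds.
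\end{proof}

\section{Non-ergodicity for inhomogeneous drifts}

The contraction argument under \eqref{diss} works equally well for drifts depending on $(t,x)$. In this section we show that Theorem \ref{add} does not extend in this way. Fix a smooth odd function $b_0$ with $b_0'\le-1$, $b_0(u)=-u$ for $|u|\le2$, and $b_0(u)=-u^3$ for large $|u|$.

\begin{theorem}\label{memory}
There are a smooth function $g:[0,\infty)\times\R\times\R\to[0,1]$ with bounded derivatives, and constants $\Lambda,\delta>0$, with the following property. For all small $\eps>0$, the solutions $u^0,u^1$ of
\[
du=\tfrac12\partial_{xx}u\,dt+\big(b_0(u)+g(t,x,u)\big)dt+\eps W(dt,dx)
\]
started from the constants $0$ and $1$ satisfy
\[
\EE u^1(3n\Lambda,3j\Lambda)-\EE u^0(3n\Lambda,3j\Lambda)\ge\delta/2,\qquad n\ge1,\ j\in\mathbb Z.
\]
\end{theorem}

The drift satisfies (H1) and (H2) uniformly in $(t,x)$. We first construct a discrete memory and then embed it in the equation.

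A \emph{circuit} acts on $\{0,1\}^{\mathbb Z}$, whose coordinates we call wires. At each step it partitions the wires into singletons and adjacent pairs. It applies the identity gate to each singleton, and to each pair one of the gates
\[
(x,y)\mapsto(x\wedge y,x\vee y)\quad\text{(sort)},\qquad(x,y)\mapsto(x,x)\ \text{ or }\ (y,y)\quad\text{(copy)}.
\]
Suppose that some gates are marked as faulty. A \emph{$0$-run} is a configuration $\xi(n,j)$ with $\xi(0,\cdot)=0$ in which the outputs of each non-faulty gate are at most the values that the gate assigns to its inputs. A \emph{$1$-run} starts from $1$ and satisfies the reverse inequalities.

\begin{lemma}\label{circ}
There are a circuit and $p_0>0$ with the following property. Suppose that each finite set $S$ of gates is entirely faulty with probability at most $p_0^{|S|}$. Then every $i$-run, $i\in\{0,1\}$, satisfies $\PP(\xi(n,j)\ne i)\le\frac14$ for all $n,j$.
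\end{lemma}

\begin{proof}
Replace each wire by a block of $36$ wires, and each gate by the following gadget. First sort each input block. Then stretch its middle third over the whole block, so that each of these values occupies three consecutive wires. For a sort gate, next sort the $72$ wires together. For a copy gate, next stretch the source block over both blocks.

Sorting uses only sort gates. Stretching uses only copy gates, moving the outermost values first. Pad all gadgets with identities to a common depth $U\ge2$, and let $B$ bound their number of gates. By compactness, there are circuits $\mathcal C_0,\mathcal C_1,\dots$ such that $\mathcal C_k$ is obtained from $\mathcal C_{k+1}$ by this substitution. We use $\mathcal C_0$. We treat $0$-runs, the other case being symmetric.

Decode a block as $0$ if it contains at most $12$ ones, and as $1$ otherwise. Without faults, a block decoded as $0$ is identically zero after the first stretch. Hence an output block of a fault-free gadget is identically zero whenever the simulated gate, applied to the decoded inputs, gives $0$ there.

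One fault alters at most two wires. Sort gates do not increase the Hamming distance. In a stretch by a factor $s$, each wire at each step is the ancestor of at most $s$ outputs. So one fault alters at most $2\cdot3\cdot2=12$ outputs of the gadget. Call a gate of $\mathcal C_{k+1}$ faulty if its gadget contains at least two faulty gates. By the monotonicity of the gates, decoding turns a $0$-run $\xi^k$ of $\mathcal C_k$ into a $0$-run $\xi^{k+1}$ of $\mathcal C_{k+1}$.

Since gadgets are disjoint, the faults of $\mathcal C_k$ satisfy the hypothesis of the lemma with $p_k=B^{-2}(B^2p_0)^{2^k}$. A wire of $\xi^k$ carries $0$ if its gadget and the at most two preceding gadgets are fault-free, and the at most four decoded inputs of the latter are $0$. Thus $\pi_k(n)=\sup_{n'\le n,\,j}\PP(\xi^k(n',j)=1)$ satisfies
\[
\pi_k(n)\le3Bp_k+4\pi_{k+1}(\lfloor n/U\rfloor),\qquad\pi_k(0)=0.
\]
Hence $\pi_0(n)\le3B\sum_k4^kp_k\le\frac14$ if $p_0$ is small.
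\end{proof}

\begin{proof}[Proof of Theorem \ref{memory}]
\textbf{Step 1.} We construct $g$.

The \emph{parents} of a node $(n,i)\in\mathbb N\times\mathbb Z$ are the active nodes among $(n-1,i)$ and $(n-1,i\pm1)$. An active node computes the AND or the OR of its parents. Wire $j$ at step $n$ is represented by the active node $(3n,3j)$. For an identity gate we also activate $(3n+1,3j)$ and $(3n+2,3j)$. For a sort gate on the wires $j,j+1$ we activate the positions $3j+1,3j+2$ in the rows $3n+1$ and $3n+2$. The two nodes of row $3n+2$ compute AND and OR, respectively. For a copy gate we do the same, but omit the node of row $3n+1$ which would carry the discarded input. This network computes the circuit of Lemma \ref{circ}.

Give the node $P=(n,i)$ the cell $(n\Lambda,i\Lambda)+[0,\eta]^2$. Let $\alpha\not\equiv0$ be smooth and supported in $(0,\eta)^2$, with $0\le\alpha\le1$. Let $\Theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set
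\[
g(t,x,u)=\sum_{P=(n,i)\text{ active}}\alpha(t-n\Lambda,x-i\Lambda)\,\Theta\Big(\frac{u-\theta_P}{\delta}\Big).
\]
To choose the parameters, put $\Gamma(t,x)=e^{-t}p_t(x)$ and
\[
w_0=\Gamma(\Lambda,0)\iint\alpha,\qquad w_1=\Gamma(\Lambda,\Lambda)\iint\alpha,\qquad\delta=w_1/100.
\]
The middle parent has weight $w_0$, and the other two have weight $w_1<w_0$. Note that
\[
\Gamma(n\Lambda,i\Lambda)=(2\pi n\Lambda)^{-1/2}e^{-\Lambda(n+i^2/(2n))}.
\]
The exponent $n+i^2/(2n)$ is at most $3/2$ at the three parent positions, and at least $2$ at all other positions with $n\ge1$. We can therefore choose $\Lambda$ large and then $\eta$ small so that two properties hold on each cell. First, a parent on which $\Theta=1$ contributes its weight to $\Gamma*g$, up to an error $\delta$. Second, all nodes other than the node itself and its parents contribute at most $\delta$ in total.

Take $\theta_P=w_1/2$ for an OR node. For an AND node, let $\theta_P$ be the total weight of its parents minus $w_1/2$. In row $0$, take $\theta_P=\frac12$.

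\textbf{Step 2.} We show that the solutions produce runs of the circuit.

The field $z$ is now Gaussian and common to both solutions. Call a node faulty if $|z|>\delta$ somewhere within distance $2R$ of its cell, where $R$ is a large constant. Consider a non-faulty node. Lemma \ref{local} gives $|v|\le C$ within distance $2R-2$. We have $\partial_tv\le\frac12\partial_{xx}v-v+1$ where $v\ge\delta$, and $\partial_tv\ge\frac12\partial_{xx}v-v$ where $v\le-\delta$. For large $R$, the maximum principle then gives $|u|\le2$ within distance $R$.

In that region, $\varrho=v-\Gamma*g-e^{-t}u(0)$ is bounded by a constant, vanishes at $t=0$, and solves $\partial_t\varrho=\frac12\partial_{xx}\varrho-\varrho$. For large $R$ it follows that
\begin{equation}\label{rep}
|u-\Gamma*g-e^{-t}u(0)|\le2\delta\qquad\text{on the cell}.
\end{equation}

Call a node \emph{silent} if $u^0\le\theta_P$ on its cell, and \emph{firing} if $u^1\ge\theta_P+\delta$ on its cell. By \eqref{rep}, a non-faulty OR node with a firing parent is firing. So is a non-faulty AND node all of whose parents are firing.

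Next, take a non-faulty OR node all of whose parents are silent, or a non-faulty AND node with a silent parent. On its cell, $u^0$ is at most $\theta_P-w_1/4$ plus the node's own contribution to $\Gamma*g$. This contribution is continuous and starts from zero. As long as it is below $w_1/4$, the node adds nothing to $g$. Hence it remains zero, and the node is silent. Non-faulty nodes of row $0$ are both silent and firing.

Call a gate faulty if one of its nodes is faulty, counting row $0$ with the gates of the first step. We have shown that the indicators of the non-silent wire nodes form a $0$-run, and that those of the firing wire nodes form a $1$-run. Here the values at step $0$ are set to $0$ and $1$, respectively.

\textbf{Step 3.} We estimate the probability of faults.

For a finite set $S$ of gates, let $Y_S$ be the sum over $S$ of the suprema of $|z|/\eps$ on the corresponding neighbourhoods. Then $Y_S$ is the supremum of a centred Gaussian family, and $\EE Y_S\le C|S|$ by \eqref{tail}. The covariance of $z/\eps$ decays exponentially in space and time, so the variances in this family are at most $C|S|$. By the Gaussian concentration inequality,
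\[
\PP(\text{all gates in }S\text{ are faulty})\le\PP(Y_S\ge\delta|S|/\eps)\le e^{-c|S|/\eps^2}
\]
for small $\eps$. By Lemma \ref{circ}, each wire node is both silent and firing with probability at least $\frac12$. On this event $u^1-u^0\ge\delta$ on its cell. Since $u^1\ge u^0$ everywhere, the theorem follows.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AMac} Z. P. Adams and J. MacLaurin. The isochronal phase of stochastic PDE and integral equations: metastability and other properties. arXiv:2210.10681.
\bibitem{AW} D. G. Aronson and H. F. Weinberger. Multidimensional nonlinear diffusion arising in population genetics. \emph{Adv. Math.} 30 (1978).
\bibitem{AT} E. Ashkarian and S. Tindel. Invariant measures for stochastic heat equations with dissipative drift in the whole space. arXiv:2611.32422.
\bibitem{AM} S. Assing and R. Manthey. Invariant measures for stochastic heat equations with unbounded coefficients. \emph{Stochastic Process. Appl.} 103 (2003).
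\bibitem{BDW} R. Bauerschmidt, B. Dagallier and H. Weber. Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics. arXiv:2504.08606.
\bibitem{BB} S. Brassesco and P. Butt\`a. Interface fluctuations for the $D=1$ stochastic Ginzburg--Landau equation with nonsymmetric reaction term. \emph{J. Stat. Phys.} 93 (1998).
\bibitem{BPSV} S. Brassesco, E. Presutti, V. Sidoravicius and M. E. Vares. Ergodicity of a Glauber+Kawasaki process with metastable states. \emph{Markov Process. Related Fields} 6 (2000).
\bibitem{BS} O. Butkovsky and M. Scheutzow. Couplings via comparison principle and exponential ergodicity of SPDEs in the hypoelliptic setting. \emph{Comm. Math. Phys.} 379 (2020).
\bibitem{Ce} S. Cerrai. \emph{Second Order PDE's in Finite and Infinite Dimension}. Lecture Notes in Math. 1762, Springer, 2001.
\bibitem{DHYZ} P. Duch, M. Hairer, J. Yi and W. Zhao. Ergodicity of infinite volume $\Phi^4_3$ at high temperature. arXiv:2508.07776.
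\bibitem{DN} R. Durrett and C. Neuhauser. Particle systems and reaction-diffusion equations. \emph{Ann. Probab.} 22 (1994).
\bibitem{FM} P. C. Fife and J. B. McLeod. The approach of solutions of nonlinear diffusion equations to travelling front solutions. \emph{Arch. Rational Mech. Anal.} 65 (1977).
\bibitem{Fu} T. Funaki. The scaling limit for a stochastic PDE and the separation of phases. \emph{Probab. Theory Related Fields} 102 (1995).
\bibitem{Ga} P. G\'acs. Reliable cellular automata with self-organization. \emph{J. Stat. Phys.} 103 (2001).
\bibitem{Gr} L. F. Gray. The positive rates problem for attractive nearest neighbor spin systems on $\mathbb Z$. \emph{Z. Wahrsch. Verw. Gebiete} 61 (1982).
\bibitem{HM} M. Hairer and J. C. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} 164 (2006).
\bibitem{He} D. Henry. \emph{Geometric Theory of Semilinear Parabolic Equations}. Lecture Notes in Math. 840, Springer, 1981.
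\bibitem{Ho} R. Holley. Possible rates of convergence in finite range, attractive spin systems. \emph{Contemp. Math.} 41 (1985).
\bibitem{MO} F. Martinelli and E. Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case. \emph{Comm. Math. Phys.} 161 (1994).
\bibitem{MW} A. Moinat and H. Weber. Local bounds for stochastic reaction diffusion equations. \emph{Electron. J. Probab.} 25 (2020).
\bibitem{RV} M. G. Reznikoff and E. Vanden-Eijnden. Invariant measures of stochastic partial differential equations and conditioned diffusions. \emph{C. R. Math. Acad. Sci. Paris} 340 (2005).
\bibitem{Sa} M. Salins. Existence and uniqueness for the mild solution of the stochastic heat equation with non-Lipschitz drift on an unbounded spatial domain. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 9 (2021).
\bibitem{SZZ} S. Shang, J. Zhai and T. Zhang. Ergodicity of stochastic reaction-diffusion equations on unbounded domains driven by space-time white noise. arXiv:2606.26619.
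\bibitem{Sh} T. Shiga. Two contrasting properties of solutions for one-dimensional stochastic partial differential equations. \emph{Canad. J. Math.} 46 (1994).
\bibitem{Ts} B. S. Tsirelson (Cirel'son). Reliable storage of information in a system of locally interacting unreliable elements. In \emph{Locally Interacting Systems and Their Application in Biology}, Lecture Notes in Math. 653, Springer, 1978.
\end{thebibliography}
\end{document}
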